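\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{{\sc Theorem}}
\newtheorem{lemma}{{\sc Lemma}}
\newtheorem{defn}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cyc}{\sum\nolimits'}

\title{Strong local minima without saddle points in the Calculus of Variations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the classical Calculus of Variations two strict local minimizers of a
coercive functional are accompanied by a third extremal. We show that this
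principle fails for vector-valued maps. For every $N$ we construct a coercive
functional with a smooth, strongly polyconvex Lagrangian whose Euler-Lagrange
system, with natural boundary conditions, has exactly $N$ weak solutions, all
of them non-degenerate strong local minimizers. Under a smooth non-potential
load the same system can have no weak solution at all. Thus the mountain pass
theorem, the Morse relations and degree theory do not extend to quasiconvex
integrals. We also prove that every potential well of a quasiconvex integral
contains a strong local minimizer, and that a mountain pass can be lost only
through a non-compact sequence of metastable states.
\end{abstract}

\section{Introduction}
The subject of this paper is the set of all extremals of a functional
\begin{equation}\label{energy}
E(y)=\int_\Omega\{W(x,\nabla y)+g(x,y)\}\,dx .
\end{equation}
Here $\Omega\subset\R^d$ is a bounded connected open set of class $C^1$, and
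$y$ takes values in $\R^m$. The admissible class $\CA$ is a translate of
\[
\Var(\CA)=\{\varphi\in W^{1,p}(\Omega;\R^m):\varphi=0\text{ on }\partial\Omega_1\},
\]
where $1<p<\infty$ and $\partial\Omega_1$ is a relatively open, possibly empty,
part of the boundary. We write $(\cdot,\cdot)$ for Euclidean inner products,
and $\|\cdot\|_p$, $\|\cdot\|_{1,p}$ for the norms of $L^p$ and $W^{1,p}$. The
class $C_b^\infty$ consists of the smooth functions that are bounded together
with each of their derivatives.

\begin{defn}
A map $y\in\CA$ is an \textbf{extremal} if
\[
\int_\Omega\{(W_F(x,\nabla y),\nabla\varphi)+(g_y(x,y),\varphi)\}\,dx=0
\quad\text{for all }\varphi\in\Var(\CA).
\]
It is an \textbf{$L^r$-local minimizer} if it minimizes $E$ among the
admissible maps close to it in $L^r$. An $L^\infty$-local minimizer is called
\textbf{strong}.
\end{defn}
Every $L^r$-local minimizer is strong. No regularity beyond $y\in\CA$ is asked
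of an extremal.

\begin{defn}
A Lagrangian $W(F)$ is \textbf{strongly polyconvex} if, for some $\beta>0$,
$W(F)-\beta|F|^2$ is a convex function of the minors of $F$. It is
\textbf{uniformly quasiconvex in the interior and at the boundary} if, for some
$\beta>0$,
\begin{equation}\label{qcx}
\int_H\{W(F+\nabla\varphi)-W(F)-(W_F(F),\nabla\varphi)\}\,dx\ge
\beta\int_H|\nabla\varphi|^2dx
\end{equation}
for all $F$, all half-spaces $H$, and all compactly supported Lipschitz maps
$\varphi:\R^d\to\R^m$.
\end{defn}

Grabovsky and Mengesha \cite{grme07} proved that a $C^1$ extremal with
uniformly positive second variation is a $W^{1,\infty}$ weak-* local minimizer,
provided inequalities of the form \eqref{qcx} hold along it. Their theorem was
extended to strong local minima in \cite{grme09,camp17,cako20}. Such results
test an extremal that is already known. The question behind them, Problem~9 of
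Ball \cite{ball02}, asks for general methods that \emph{produce} local
minimizers that are not global, as well as other equilibria. Local minimizers
have been obtained from the topology of $\Omega$ \cite{posi97,tahe05} and from
incompatible energy wells \cite{baja15}. For the other equilibria Ball suggests
Morse theory and mountain pass methods, and points out the difficulty of
verifying a Palais-Smale condition. A model problem was treated by Zhang
\cite{zhan01}.

When $d=1$ or $m=1$, condition \eqref{qcx} means uniform convexity, and these
methods work. Under standard growth and coercivity assumptions, two strict
local minimizers force a third extremal \cite{amra73,puse85}, and the
equilibrium equations remain solvable when the load has no potential
\cite{leli65}. The underlying compactness comes from the monotonicity of $W_F$,
and it survives under quasimonotonicity \cite{zhan88}. For quasiconvex and
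polyconvex Lagrangians it fails, by the examples of M\"uller and \v{S}ver\'ak
\cite{musv03} and Sz\'ekelyhidi \cite{szek04}; see also \cite{krta03}. Those
examples, however, have too \emph{many} extremals. They leave open whether the
extremals predicted by topology can be missing.

We show that they can. Our Lagrangian is smooth, independent of $x$, strongly
polyconvex, and satisfies \eqref{qcx}. For suitable smooth loads we determine
all weak solutions, and find a prescribed number of strong local minimizers and
nothing else. By contrast, the part of Morse theory that concerns minima does
extend to quasiconvex integrals, and it gives a general existence theorem for
strong local minimizers.

Our counterexamples have a free boundary and $m\ge7$. They are not frame
indifferent. We do not know whether saddle points can be missing in the pure
Dirichlet problem, or in three-dimensional elasticity.

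\section{The strategy for removing saddle points}
We want a valley that climbs out of a local minimum and reaches the height of
the pass only at its infinitely distant end. Sublevel sets are bounded, so the
valley has to consist of finer and finer oscillations. The main difficulty is
to exclude all other weak solutions, for which no regularity theory is
available.
\begin{enumerate}
\item[\textbf{Step 1.}] Find a polyconvex Lagrangian with a connected family of
stress-free states of arbitrarily high frequency, whose weak limit is not in
equilibrium.
\item[\textbf{Step 2.}] Show that this family is isolated among all weak
solutions, with estimates that allow for small loads.
\item[\textbf{Step 3.}] Add a scalar unknown $s$, and a load that selects one
member of the family for each $s>0$, with the frequency tending to infinity as
$s\to0$. Every extremal satisfies $\int_\Omega g_s\,dx=0$. Make this integral
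positive away from the selected states, so that only Step~2 is needed to
classify the extremals.
\item[\textbf{Step 4.}] Join several such valleys by ranges of $s$ in which
$g_s>0$.
\end{enumerate}
The states in Step~1 are made of three resonant plane waves. These waves, and
the cubic that couples them, come from \v{S}ver\'ak's rank-one convex function
that is not quasiconvex \cite{sver92}. We use the complex version of his
example, described in \cite{mull99}, where the gradients fill a torus without
rank-one connections. Recently Guerra and Tione \cite{guti26} made a related
torus the set of global minima of a strongly polyconvex Lagrangian, in order to
construct a singular minimizer. Our torus is a set of local minima only. The
observation that we add is that the cubic can be weak enough for polyconvexity
and still strong enough to make the torus stress-free.

\section{Non-existence and existence theorems}
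In the first two theorems $p=2$ and $\partial\Omega_1=\emptyset$.

\begin{theorem}[Minima without saddle points]\label{th:main}
Let $d\ge2$ and $m\ge7$. There is a Lagrangian $W(F)$, the sum of a positive
definite quadratic form and a $C_b^\infty$ function, which is strongly
polyconvex, satisfies \eqref{qcx}, and has the following property.

For every $\Omega$ and every $N\ge1$ there is
$g\in C^\infty(\overline\Omega\times\R^m)$, with $g_{yy}$ bounded and
$g\ge c|y|^2-C$ for some $c>0$, such that $E$ has exactly $N$ extremals
$y_0,\dots,y_{N-1}$ in $W^{1,2}(\Omega;\R^m)$. They are smooth, and there are
$c,r>0$ such that
\begin{equation}\label{strict}
E(y_i+\varphi)\ge E(y_i)+c\|\varphi\|_{1,2}^2
\quad\text{whenever }\|\varphi\|_2\le r .
\end{equation}
In particular, every extremal is a strict strong local minimizer with uniformly
positive second variation.
\end{theorem}

This functional is coercive, sequentially weakly lower semicontinuous, and of
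class $C^{1,1}$ on a Hilbert space. For $N\ge2$ it has the mountain pass
geometry, and its Morse polynomial is the constant $N$. The next theorem shows
that existence proofs by degree theory fail as well.

\begin{theorem}[A load without equilibria]\label{th:none}
Let $W$ be as in Theorem~\ref{th:main}. For every $\Omega$ there are a positive
definite diagonal matrix $D$ and
$b\in C_b^\infty(\overline\Omega\times\R^m;\R^m)$ such that the problem
\[
-\nabla\cdot W_F(\nabla y)+Dy=b(x,y)\ \text{ in }\Omega,\qquad
W_F(\nabla y)\nu=0\ \text{ on }\partial\Omega,
\]
where $\nu$ is the outer normal, has no weak solution in
$W^{1,2}(\Omega;\R^m)$.
\end{theorem}

For the positive results $d$, $m$, $p$ and $\partial\Omega_1$ are arbitrary. We
assume the following.
\begin{enumerate}
\item[(H)] The functions $W$, $W_F$, $g$, $g_y$ are continuous for
$x\in\overline\Omega$, and $W$ is quasiconvex in $F$. As $t\to\infty$,
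$t^{-p}W(x,tF)$ converges to a positive limit $W^\infty(x,F)$, uniformly for
$x\in\overline\Omega$ and $|F|=1$. Finally, $|g_y|\le C(1+|y|^{p-1})$, and the
sublevel sets of $E$ are bounded in $\CA$.
\end{enumerate}
A \textbf{well} at level $c$ is a connected component of the open set $\{E<c\}$
in the norm topology of $\CA$.

\begin{theorem}[Wells and passes]\label{th:wells}
Assume {\rm(H)}.
\begin{enumerate}
\item[(a)] The infimum of $E$ over any well is attained at an $L^p$-local
minimizer. If $c'<c$, only finitely many wells at level $c$ meet
$\{E\le c'\}$.
\item[(b)] Let $c$ be the infimum of $\max E$ over the continuous paths in
$\CA$ from $y_0$ to $y_1$, and suppose that $c>\max\{E(y_0),E(y_1)\}$. If no
extremal has energy $c$, then there are $\eta_n\to0^+$, maps $v_n\in\CA$, and
$L^p$-local minimizers $u_n$ of $E+\eta_n\|\cdot-v_n\|_{1,p}^p$, such that
\[
\|u_n-v_n\|_{1,p}\to0,\qquad E(u_n)\to c,\qquad
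u_n\rightharpoonup y\ \text{ with }E(y)<c .
\]
\end{enumerate}
\end{theorem}

By part (a), an energy barrier along norm-continuous paths is enough to produce
a strong local minimizer. By part (b), the Palais-Smale condition is needed
only along local minimizers of slightly perturbed functionals.
Theorem~\ref{th:main} with $N=2$ shows that this remaining obstruction does
occur.

Sections~\ref{sec:pot} and~\ref{sec:lag} carry out Step~1 of the strategy, and
Sections~\ref{sec:iso}, \ref{sec:val} and~\ref{sec:prf} carry out Steps~2, 3
and~4. Section~\ref{sec:wells} proves Theorem~\ref{th:wells} independently.
Throughout, $\theta$ is a fixed smooth non-increasing function, equal to $1$ on
$(-\infty,1/2]$ and to $0$ on $[1,\infty)$.

\section{The three-wave potential}\label{sec:pot}
We regard $\C^3$ as the Euclidean space $\R^6$, and write $\cyc$ for a sum over
the three cyclic permutations $(j,k,l)$ of $(1,2,3)$. Let
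\[
\CK=\{a\in\C^3:|a_1|=|a_2|=|a_3|=1,\ a_1a_2a_3=1\},\qquad
\CD_R=\{a\in\C^3:\max_j|a_j|\le R\}.
\]
A \emph{cross form} is a real linear combination of products of a real
coordinate of $z_j$ with a real coordinate of $z_k$, where $j\ne k$. Cross
forms will play the role of null Lagrangians.

\begin{lemma}\label{lem:w}
There are $\delta\in(0,1/20]$, a function $w:\C^3\to\R$ that differs from a
positive multiple of $|z|^2$ by a $C_b^\infty$ function, a bounded family of
cross forms $B_a$, $a\in\C^3$, and a smooth family of cross forms $B'_a$,
$a\in\CK$, with the following properties.
\begin{enumerate}
\item[(a)] $w(a+z)-w(a)-(Dw(a),z)\ge\delta|z|^2+B_a(z)$ for all $a,z\in\C^3$.
\item[(b)] $(Dw(a+z),z)\ge\delta|z|^2+B'_a(z)$ for all $a\in\CK$, $z\in\C^3$.
\item[(c)] If $a\in\CK$, then $Dw(a)=0$ and $D^2w(a)\ge0$. The kernel of
$D^2w(a)$ consists of the vectors $(\ii t_ja_j)_{j=1}^3$ with $t_j\in\R$ and
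$t_1+t_2+t_3=0$.
\item[(d)] $Dw(0)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $f_0(z)=\frac12|z|^2-\re z_1z_2z_3$. This function is
invariant under componentwise multiplication by elements of $\CK$, and $Df_0=0$
on $\CK$. Write $b=a+z$. Since $3z_1z_2z_3=\cyc z_jz_k(b_l-a_l)$,
\begin{equation}\label{cubic}
f_0(b)-f_0(a)-(Df_0(a),z)=\tfrac12|z|^2-\tfrac13\re\cyc z_jz_kb_l
-\tfrac23\re\cyc z_jz_ka_l .
\end{equation}
The last term, with its sign, is a cross form $\widetilde B_a(z)$. If
$b\in\CD_{6/5}$, the first two terms add up to at least $|z|^2/10$.

Next take $a=(1,1,1)$ and $z=\xi+\ii\eta$. Then $(Df_0(b),z)=H(z)+B'(z)$, where
\[
H(z)=|z|^2-\re\cyc z_jz_kb_l+\cyc\xi_j\xi_k,\qquad
B'(z)=-\cyc(\re z_jz_k+\xi_j\xi_k).
\]
Near $z=0$ we have
$H=|z|^2+\cyc\eta_j\eta_k+O(|z|^3)\ge\frac12|z|^2-O(|z|^3)$. If $b\in\CD_1$,
then $\xi_j<0$ unless $z_j=0$, and therefore
\[
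H(z)\ge\tfrac12\cyc(|z_j|-|z_k|)^2+\cyc\xi_j\xi_k>0\quad\text{for }z\ne0 .
\]
By compactness there are $R\in(1,6/5]$ and $\delta\in(0,1/20]$ such that
$H(z)\ge2\delta|z|^2$ for $b\in\CD_R$. For general $a\in\CK$ put
$B'_a(z)=B'(\bar a_1z_1,\bar a_2z_2,\bar a_3z_3)$. By invariance,
\begin{equation}\label{cubic2}
(Df_0(b),z)\ge2\delta|z|^2+B'_a(z),\qquad a\in\CK,\ b\in\CD_R .
\end{equation}

\textbf{Step 2.} We now make the torus stable. Choose
$\chi\in C_c^\infty((\frac12,\frac32))$ with $\chi(r)=2(r-1)$ near $r=1$,
$\chi'\ge-\delta/2$ and $|\chi|\le\delta/4$. Add to
$\int_1^{|\zeta|}\chi(r)\,dr$ a small smooth function of $\zeta\in\C$,
supported in $|\zeta|<1/2$, with non-zero gradient at the origin. We obtain
$\omega\in C^\infty(\C)$ such that
\[
D^2\omega\ge-\delta,\qquad D\omega(0)\ne0,\qquad
\omega(\zeta)=(|\zeta|-1)^2\ \text{ near }|\zeta|=1 .
\]
Let $f(z)=f_0(z)+\sum_j\omega(z_j)$. By \eqref{cubic} and \eqref{cubic2}, $f$
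satisfies (a), with $\widetilde B_a$, and (b), as long as $a,a+z\in\CD_R$. It
satisfies (d) by construction. It satisfies (c) by invariance near $\CK$,
because its Hessian form at $(1,1,1)$ is
\[
|\xi|^2+\cyc(\xi_j-\xi_k)^2+(\eta_1+\eta_2+\eta_3)^2 .
\]

\textbf{Step 3.} It remains to extend $f$. Let $\varrho$ be smooth and convex
on $\R$, zero on $(-\infty,1]$, affine near $+\infty$, with
$\varrho(R^2)\ge4$. The function $v(z)=|z|^2-4+\sum_j\varrho(|z_j|^2)$
satisfies $D^2v\ge2$. Moreover, $v\le-1$ on $\CD_1$, and $v\ge|z|^2$ outside
the interior of $\CD_R$. Let
$\mathsf m(\alpha,\alpha')=\frac12(\alpha+\alpha'+\mathsf a(\alpha-\alpha'))$,
where $\mathsf a$ is smooth and convex, and $\mathsf a(t)=|t|$ for $|t|\ge1$.
This regularized maximum is convex, is at least $\max\{\alpha,\alpha'\}$, and
has gradient of the form $(t,1-t)$ with $t\in[0,1]$. For large $L$ define
\[
w=\mathsf m(f,Lv)\ \text{ in }\CD_R,\qquad w=Lv\ \text{ outside }\CD_R .
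\]
Then $w=Lv$ near $\partial\CD_R$ and $w=f$ near $\CD_1$. So $w$ is smooth, has
the required form, and satisfies (c) and (d).

If $a\notin\CD_R$, then (a) holds with $B_a=0$, because $w\ge Lv$ with equality
near $a$. If $a\in\CD_R$, put
$P(z)=f(a)+(Df(a),z)+\delta|z|^2+\widetilde B_a(z)$. We have $P(z)\le f(b)$ for
$b\in\CD_R$. For $b\notin\CD_R$ we have $P(z)\le Lv(b)-1$, if $L$ is large
independently of $a$. Hence $w(b)\ge\mathsf m(P(z),Lv(b))$ for all $z$.
Replacing $\mathsf m$ by its tangent plane at $(f(a),Lv(a))$ gives (a), with
$B_a=t\widetilde B_a$.

To prove (b), write $Dw(b)=tDf(b)+(1-t)LDv(b)$. If $t>0$, then $b\in\CD_R$, and
$(Df(b),z)$ has the required lower bound. If $t<1$, then
$Lv(b)\ge-1-\max_{\CD_R}|f|$, so $v(b)\ge-1\ge v(a)$ for large $L$. Thus
$(Dv(b),z)\ge v(b)-v(a)+|z|^2\ge|z|^2$, and $L(Dv(b),z)$ has the required lower
bound too.
\end{proof}

\section{The Lagrangian}\label{sec:lag}
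Fix unit vectors $n_1,n_2,n_3\in\R^d$ with zero sum. We view
$G\in\R^{6\times d}$ as three rows $G_j\in\C^d$, and define
\[
G^\parallel_j=G_j\cdot n_j\in\C,\qquad G_j^\perp=G_j-G_j^\parallel n_j .
\]
Then $|G|^2=|G^\parallel|^2+|G^\perp|^2$. The next lemma says that cross forms
in $G^\parallel$ are almost null Lagrangians, even when there is no boundary
condition.

\begin{lemma}\label{lem:cross}
For each $\epsilon>0$ there is $\Lambda_\epsilon$, depending only on $\epsilon$
and $d$, with the following properties. Let $B$ be a cross form with
coefficients bounded by $1$.
\begin{enumerate}
\item[(a)] Some linear combination $J(G)$ of $2\times2$ minors satisfies
\[
|B(G^\parallel)-J(G)|\le\epsilon|G|^2+\Lambda_\epsilon|G^\perp|^2 .
\]
\item[(b)] If the coefficients of $B$ are functions in $C^1(\overline\Omega)$,
then for all $\psi\in W^{1,2}(\Omega;\C^3)$
\[
\Big|\int_\Omega B((\nabla\psi)^\parallel)\,dx\Big|\le
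\epsilon\|\nabla\psi\|_2^2+\Lambda_\epsilon\|(\nabla\psi)^\perp\|_2^2
+C\|\psi\|_2^2 .
\]
Here $C$ depends on $\epsilon$, $\Omega$ and the $C^1$ norms of the
coefficients. For constant coefficients and compactly supported $\psi$, the
inequality holds on any half-space with $C=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat one product $\partial_{n_j}u\,\partial_{n_k}u'$, where $u$
is a real component of $\psi_j$ and $u'$ is a real component of $\psi_k$. Let
\[
J(u,u')=\tfrac43(\partial_{n_j}u\,\partial_{n_k}u'
-\partial_{n_k}u\,\partial_{n_j}u').
\]
Since $(n_j,n_k)=-1/2$, this differs from the product by at most
$C|\nabla\psi||(\nabla\psi)^\perp|$. This proves (a).

For a unit normal $\nu$ we have $(\nu,n_j)^2+(\nu,n_k)^2\le3/2$. Interchanging
$j$ and $k$ if necessary, we find a unit vector $e\perp n_j$ with
$(e,\nu)\le-1/2$. Therefore a half-space, and also $\Omega$ near any of its
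boundary points, coincides with a set
\[
\Sigma=\{x'+(h(x')+t)e:x'\perp e,\ t>0\},\qquad\mathrm{Lip}\,h\le2 .
\]
Let $u,u'\in W^{1,2}(\Sigma)$ have bounded support. In the coordinates $(x',t)$
put $\tilde u(x',t)=u(x',Lt)$, with $L\ge1$. Then $\tilde u$ and $u$ have the
same trace, so $\int_\Sigma J(u,u')=\int_\Sigma J(\tilde u,u')$. Also
\[
\|\nabla\tilde u\|_2^2\le C(L^{-1}\|\nabla u\|_2^2+L\|\partial_eu\|_2^2),
\qquad|\partial_eu|\le|(\nabla\psi)^\perp| .
\]
Taking $L$ large, we obtain (b) on $\Sigma$ for constant coefficients, with no
term $\|\psi\|_2^2$. The same holds for functions supported in the interior,
where $\int J=0$.

Finally, let the product have the coefficient $\alpha(x)$. Take a finite smooth
partition of unity $\sum\chi_i^2=1$ subordinate to such neighborhoods, apply
the preceding estimate to the pairs $\alpha\chi_iu$, $\chi_iu'$, and sum over
$i$. The terms containing derivatives of $\alpha$ or $\chi_i$ are bounded by
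$C\|\psi\|_2\|\psi\|_{1,2}$. Young's inequality finishes the proof.
\end{proof}

We write $y=(\phi,s)$, with $\phi\in\C^3$ and $s\in\R^{m-6}$, and define
\begin{equation}\label{W}
V(G)=w(G^\parallel)+\Lambda|G^\perp|^2,\qquad
W(\nabla y)=V(\nabla\phi)+\tfrac12|\nabla s|^2 .
\end{equation}
By Lemma~\ref{lem:w}(a),
\[
V(G+Z)-V(G)-(DV(G),Z)\ge\delta|Z|^2+B_{G^\parallel}(Z^\parallel)
+(\Lambda-\delta)|Z^\perp|^2 .
\]
Put $\beta=\delta/2$ and let $\Lambda$ be large. Lemma~\ref{lem:cross}(a) shows
that at every point $W-\beta|\cdot|^2$ is supported from below by an affine
function of the minors. So $W$ is strongly polyconvex.
Lemma~\ref{lem:cross}(b) gives \eqref{qcx}. For the quadratic forms
\[
\CQ_a(Z)=\delta|Z^\parallel|^2+B'_a(Z^\parallel)+2\Lambda|Z^\perp|^2,
\qquad a\in\CK,
\]
it also gives
\begin{equation}\label{garding}
\int_\Omega\CQ_{a(x)}(\nabla\psi)\,dx\ge\beta\|\nabla\psi\|_2^2-C\|\psi\|_2^2,
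\qquad a(\cdot)\in C^1(\overline\Omega;\CK).
\end{equation}
Only $C$ depends on $\Omega$ and on the $C^1$ norm of $a(\cdot)$. We fix such a
$\Lambda$, which completes the definition of $W$.

\section{The isolation principle}\label{sec:iso}
Let $\CP$ be the set of parameters $q=(\kappa,\vartheta,z)$, where $\kappa>0$,
$\vartheta\in\R^3$ has zero sum, and $z\in\C^3$. Define
$\Psi_q:\overline\Omega\to\C^3$ by
\[
(\Psi_q)_j=z_j+\frac{a_j(x)}{\ii\kappa},\qquad
a_j(x)=\exp\ii\big(\kappa(n_j,x)+\vartheta_j\big).
\]
Then $(\nabla\Psi_q)^\perp=0$ and $(\nabla\Psi_q)^\parallel=a(x)\in\CK$. By
Lemma~\ref{lem:w},
\begin{equation}\label{free}
DV(\nabla\Psi_q)=0,\qquad D^2V(\nabla\Psi_q)\ge0,\qquad
(DV(\nabla\Psi_q+Z),Z)\ge\CQ_{a(x)}(Z).
\end{equation}
The derivative of $\nabla(\Psi_q)_j$ in the direction
$(\dot\kappa,\dot\vartheta,\dot z)$ is
\begin{equation}\label{tangent}
\ii\big(\dot\kappa(n_j,x)+\dot\vartheta_j\big)a_j(x)n_j .
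\end{equation}
In particular, the differential of $q\mapsto\Psi_q$ is injective. Let $T_q$ be
its range, and $\Pi_q$ the orthogonal projection of $L^2$ onto $T_q$. Put
\[
\CM_q(\psi)=\int_\Omega(DV(\nabla\Psi_q+\nabla\psi),\nabla\psi)\,dx .
\]

\begin{lemma}\label{lem:coer}
Let $\CP_0\subset\CP$ be compact and $\eta>0$. There are $c,r>0$ such that
\[
\CM_q(\psi)+\eta\|\Pi_q\psi\|_2^2\ge c\|\psi\|_{1,2}^2
\quad\text{for }q\in\CP_0,\ \|\psi\|_2\le r .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} Suppose that $\chi\in W^{1,2}$ and
$D^2V(\nabla\Psi_q)\nabla\chi=0$ a.e. We claim that $\chi\in T_q$. By
Lemma~\ref{lem:w}(c), $\nabla\chi_j=\ii t_ja_jn_j$ with real $t_j\in L^2$ of
zero sum. Since this field is a gradient, the distributional derivatives of
$t_j$ in directions orthogonal to $n_j$ vanish. Hence
\[
0=\nabla^2\sum_jt_j=\sum_j(\partial_{n_j}^2t_j)\,n_j\otimes n_j .
\]
The matrices $n_j\otimes n_j$ are linearly independent, and $\Omega$ is
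connected. So $t_j=\dot\kappa_j(n_j,x)+\dot\vartheta_j$ with constant
coefficients. The identity $\sum t_j=0$ makes the $\dot\kappa_j$ equal and
gives $\sum\dot\vartheta_j=0$. The claim follows from \eqref{tangent}.

\textbf{Step 2.} Suppose that the lemma is false. As in \cite{grme07}, we
separate the size of a variation from its shape. There are $q_n\to q$ and
$\psi_n=\alpha_n\chi_n$, with $\alpha_n>0$, $\|\chi_n\|_{1,2}=1$,
$\|\psi_n\|_2\to0$ and $\chi_n\rightharpoonup\chi$, such that
\begin{equation}\label{contra}
\limsup_{n\to\infty}\alpha_n^{-2}\CM_{q_n}(\psi_n)+\eta\|\Pi_q\chi\|_2^2\le0 .
\end{equation}
By \eqref{garding} and \eqref{free}, $\chi\ne0$. Consequently $\alpha_n\to0$.

Let $a(x)$ correspond to $q$. The quadratic form
\[
\mathcal R_x(Z)=(D^2V(\nabla\Psi_q)Z,Z)-\CQ_{a(x)}(Z)
\]
is non-negative, by \eqref{free} with small $Z$. Let
$S_n=\{|\nabla\chi_n|\le\alpha_n^{-1/2}\}$. We use Taylor's formula on $S_n$
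and \eqref{free} on its complement, and obtain
\[
\alpha_n^{-2}\CM_{q_n}(\psi_n)\ge\int_\Omega\CQ_{a(x)}(\nabla\chi_n)\,dx
+\int_\Omega\mathcal R_x(1_{S_n}\nabla\chi_n)\,dx-o(1).
\]
The first integral is weakly lower semicontinuous, because by \eqref{garding}
it becomes convex when $C\|\chi_n\|_2^2$ is added. In the second integral
$1_{S_n}\nabla\chi_n\rightharpoonup\nabla\chi$, since
$|\Omega\setminus S_n|\to0$. Thus \eqref{contra} gives
\[
\int_\Omega(D^2V(\nabla\Psi_q)\nabla\chi,\nabla\chi)\,dx
+\eta\|\Pi_q\chi\|_2^2\le0 .
\]
By Step~1, $\chi=\Pi_q\chi=0$, which is a contradiction.
\end{proof}

Until the end of Section~\ref{sec:prf}, all equations are understood weakly,
with natural boundary conditions.

\begin{lemma}[Isolation Principle]\label{lem:iso}
For each integer $n\ge1$ there is $C_n\ge n$ with the following property. Let
$1\le\kappa\le n$ and $\Phi=\Psi_{(\kappa,0,0)}$. Suppose that
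$\phi\in W^{1,2}$ solves $\nabla\cdot DV(\nabla\phi)=h\in L^2$, and that
$\|\phi-\Phi\|_2\le1/C_n$. Then for some $q\in\CP$
\begin{equation}\label{iso1}
\|\Psi_q-\Phi\|_\infty\le C_n\|\phi-\Phi\|_2,\qquad
\|\phi-\Psi_q\|_{1,2}\le C_n\|h\|_2 .
\end{equation}
Moreover,
\begin{equation}\label{iso2}
\Big|\int_\Omega(h,\phi-\Phi)\,dx\Big|\le
C_n\|h\|_2\big(\|h\|_2+\|\phi-\Phi\|_2^2\big).
\end{equation}
\end{lemma}

\begin{proof}
All constants are uniform in $\kappa\in[1,n]$. On a small closed ball about
$q_0=(\kappa,0,0)$ we have $\|\Psi_q-\Phi\|_2\ge c|q-q_0|$. Let $q$ minimize
$\|\phi-\Psi_q\|_2$ on this ball. Then $|q-q_0|\le C\|\phi-\Phi\|_2$, which
gives the first estimate. If $\|\phi-\Phi\|_2$ is small, $q$ is an interior
point, so $\psi=\phi-\Psi_q$ satisfies $\Pi_q\psi=0$. Testing the equation with
$\psi$ and using Lemma~\ref{lem:coer}, we get
$c\|\psi\|_{1,2}^2\le\|h\|_2\|\psi\|_2$. This is the second estimate.

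Let $\tau\in T_q$ be the derivative of $\Psi_q$ in the direction $q-q_0$. Then
$D^2V(\nabla\Psi_q)\nabla\tau=0$. Since $D^3V$ is bounded,
\[
DV(\nabla\phi)=D^2V(\nabla\Psi_q)\nabla\psi+O(|\nabla\psi|^2).
\]
Testing with $\tau$ therefore gives
$|\int(h,\tau)\,dx|\le C\|\nabla\psi\|_2^2\le C\|h\|_2^2$. Now \eqref{iso2}
follows from $\phi-\Phi=\psi+\tau+O(|q-q_0|^2)$.
\end{proof}

\section{The valley}\label{sec:val}
In this section and the next $m=7$, so that $s$ is a scalar. We use three
standard estimates. The embedding $W^{1,2}\subset L^{2d/(d-1)}$ and H\"older's
inequality give, for measurable $Z\subset\Omega$,
\begin{equation}\label{sob}
\|u1_Z\|_2\le C|Z|^{1/(2d)}\|u\|_{1,2},\qquad
\int_\Omega|u|^{2+2/d}dx\le C\|u\|_2^{2/d}\|u\|_{1,2}^2 .
\end{equation}
The $L^\infty$ estimate for the Neumann problem $\Delta s=f$ gives
\begin{equation}\label{osc}
\mathrm{osc}\,s=\mathrm{ess\,sup}\,s-\mathrm{ess\,inf}\,s\le C\|f\|_d .
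\end{equation}

We have no bound on the growth of the constants $C_n$, so we let the frequency
grow very slowly. Choose positive numbers $s_n\le e^{-C_n}$, $n\ge2$, with
$s_2\le1/4$ and $s_{n+1}\le s_n/2$. For $s>0$ put
\[
\kappa(s)=1+\sum_{n\ge2}\theta(s/s_n),\qquad\Phi_s=\Psi_{(\kappa(s),0,0)} .
\]
Then $\kappa=1$ for $s\ge s_2$, and $n-1\le\kappa\le n$ on $[s_{n+1},s_n]$. For
$s\le2$, both $\kappa(s)$ and the constant of Lemma~\ref{lem:iso} at this
frequency are at most
\[
\ell(s)=C_1+\log(2/s).
\]
Also $|\kappa^{(l)}(s)|\le C(l)s^{-l}$ for $l\ge1$. Hence every derivative of
$\Phi_s(x)$ grows at most like a power of $1/s$, and
\begin{equation}\label{Phi}
|\Phi_s|=\sqrt3/\kappa(s),\qquad|\partial_s\Phi_s|\le C/s .
\end{equation}
Next let $\varpi(\phi)=\sum_{n\ge1}\epsilon_n(1-\theta(n|\phi|))$. If the
numbers $\epsilon_n>0$ are small and decrease fast enough, then
$\varpi\in C_b^\infty(\C^3)$, $\varpi$ vanishes only at $0$, and
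\begin{equation}\label{varpi}
\varpi(\phi)\le s/2\quad\text{whenever }s>0\text{ and }|\phi|\le3/\kappa(s).
\end{equation}
By \eqref{garding} and \eqref{free} we can fix $M>0$ such that
\begin{equation}\label{M}
\CM_{(1,0,0)}(\psi)+2M\|\psi\|_2^2>0\quad\text{for all }\psi\ne0 .
\end{equation}
Let $\gamma(t)=e^{-1/t}$ for $t>0$, and $\gamma(t)=0$ for $t\le0$. With a large
parameter $A\ge1$, put
\[
\mu(s)=\gamma(s/A),\qquad U(z)=\frac{|z|^2}{1+|z|^2},\qquad
\Gamma(x,\phi)=M\big(1-\theta(|\phi|/6)\big)|\phi-\Phi_1(x)|^2 .
\]
Note that $\Gamma=0$ for $|\phi|\le3$. The potential of the valley is
\begin{equation}\label{g0}
g^0(x,\phi,s)=\Gamma(x,\phi)+\mu(s)U(\phi-\Phi_s(x))
-\gamma(\varpi(\phi)-s)+\int_0^s(t-1)\mu(t)\,dt .
\end{equation}
The second term is taken to be zero for $s\le0$. It is smooth, because $\mu$
vanishes to infinite order at $0$. With $\zeta=\phi-\Phi_s$ we have
\begin{equation}\label{gs}
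g^0_s=\mu'U(\zeta)-\mu(DU(\zeta),\partial_s\Phi_s)
+\gamma'(\varpi(\phi)-s)+(s-1)\mu .
\end{equation}
Now $\mu'=A\mu/s^2$ and $|DU|\le2\sqrt U$. By \eqref{Phi} and Young's
inequality, for large $A$,
\begin{equation}\label{sign}
g^0_s\ge\tfrac12\mu'U(\zeta)+\gamma'(\varpi(\phi)-s)+(s-\tfrac54)\mu .
\end{equation}
In particular, $g_s^0>0$ whenever $s\notin[0,5/4]$.

\begin{lemma}\label{lem:valley}
If $A$ is large enough, then for every real $\lambda$ with $|\lambda|\ge1$ the
system
\begin{equation}\label{sys}
\nabla\cdot DV(\nabla\phi)=g^0_\phi(x,\phi,s),\qquad
\lambda\Delta s=g^0_s(x,\phi,s)
\end{equation}
has exactly one $W^{1,2}$ solution with $s\le2$ a.e., namely $(\Phi_1,1)$.
\end{lemma}

\begin{proof}
The pair $(\Phi_1,1)$ is a solution by \eqref{free} and \eqref{varpi}. Let
$(\phi,s)$ be any solution with $s\le2$. The constants below do not depend on
$A$, on $\lambda$, or on the solution. The functions $g^0_\phi-2M\phi$ and
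$g^0_s$ are bounded, and $(DV(G),G)\ge c|G|^2-C$. Testing the first equation
with $\phi$ and the second with $1$ gives
\begin{equation}\label{apriori}
\|\phi\|_{1,2}\le C,\qquad\int_\Omega g^0_s\,dx=0 .
\end{equation}

\textbf{Step 1.} Suppose that $s\le0$ a.e. Then
$g^0_s=\gamma'(\varpi(\phi)-s)$, so \eqref{apriori} forces $s=0$ and $\phi=0$.
Since $g^0_\phi(x,0,0)=0$, testing the first equation with linear maps gives
$DV(0)=0$. This contradicts Lemma~\ref{lem:w}(d). Hence
$s^+=\mathrm{ess\,sup}\,s$ is positive.

\textbf{Step 2.} We show that the solution is close to the valley. By
\eqref{sign}, $g^0_s\ge-\frac54\mu(s^+)$. This function has zero mean, so its
$L^1$ norm is at most $C\mu(s^+)$. It is also bounded, and \eqref{osc} yields
\[
\mathrm{osc}\,s\le C\mu(s^+)^{1/d}\le(s^+)^2/(4A)
\]
for large $A$. It follows that $s\ge s^+/2$ and $\mu(s)\ge\mu(s^+)/2$. Let
$\sigma$ be the mean value of $s$, and put $\epsilon=\mu(\sigma)=e^{-A/\sigma}$.
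Then $s/\sigma$ and $\mu(s)/\epsilon$ lie in $[1/2,2]$.

In the rest of this proof $o(1)$ denotes a quantity bounded in absolute value
by $C(\sigma/A)^\alpha$, for some constant $\alpha>0$. It is uniformly small
for large $A$, and it remains $o(1)$ after multiplication by $\ell(\sigma)$.
Any positive power of $\epsilon$, multiplied by powers of $A$ and $1/\sigma$,
is $o(1)$.

Let $\zeta(x)=\phi(x)-\Phi_{s(x)}(x)$ and $\rho=\|\zeta\|_2$. Integration of
\eqref{sign} gives $\int U(\zeta)\,dx\le C\sigma^2/A$. We have
$|\zeta|^2\le2U(\zeta)$ where $|\zeta|\le1$, and the remaining set has measure
at most $2\int U(\zeta)\,dx$. Since $|\zeta|\le|\phi|+2$, \eqref{sob} and
\eqref{apriori} show that $\rho=o(1)$. By \eqref{Phi},
$|\Phi_s-\Phi_\sigma|\le C\epsilon^{1/d}/\sigma$. Hence
$\|\phi-\Phi_\sigma\|_2=o(1)$ as well.

\textbf{Step 3.} We estimate the load $h=g^0_\phi(x,\phi,s)$.
Lemma~\ref{lem:iso} applies with $\Phi=\Phi_\sigma$, frequency
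$\kappa=\kappa(\sigma)$ and constant $\ell(\sigma)$. For large $A$,
\eqref{iso1} and \eqref{Phi} give $|\Psi_q|\le2/\kappa$. On the set
$Z=\{|\phi|>3/\kappa\}$ we therefore have
\[
|\phi-\Phi_\sigma|\ge1/\kappa,\qquad1+|\phi|\le4\kappa|\phi-\Psi_q| .
\]
The first inequality shows that $|Z|=o(1)$. The second, together with
\eqref{sob} and \eqref{iso1}, gives $\|(1+|\phi|)1_Z\|_2=o(1)\|h\|_2$.

Outside $Z$ we have $|\phi|\le3$ and $\varpi(\phi)\le\sigma/2\le s$. So the
first and third terms of \eqref{g0} vanish there with their derivatives. Thus
\[
h=\mu(s)DU(\zeta)+h_1,\qquad|h_1|\le C(1+|\phi|)1_Z .
\]
This gives $\|h\|_2\le4\epsilon\rho+o(1)\|h\|_2$, and consequently
\begin{equation}\label{load}
\|h\|_2\le C\epsilon\rho,\qquad
\|h_1\|_2+\|(1+|\phi|)1_Z\|_2=o(1)\epsilon\rho .
\end{equation}

\textbf{Step 4.} We test the second equation with $s-\sigma$, which has zero
mean. The Poincar\'e inequality, \eqref{gs} and \eqref{load} give
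\[
\|s-\sigma\|_2\le C\|g^0_s-(\sigma-1)\epsilon\|_2
\le CA\sigma^{-2}\epsilon\,(\rho+\|s-\sigma\|_2).
\]
Hence
\begin{equation}\label{const}
\|\Phi_s-\Phi_\sigma\|_2\le C\sigma^{-1}\|s-\sigma\|_2=o(1)\rho,
\end{equation}
and $\|\phi-\Phi_\sigma\|_2\le2\rho$.

\textbf{Step 5.} By \eqref{load}, \eqref{const} and \eqref{iso2},
\[
\int_\Omega\mu(s)(DU(\zeta),\zeta)\,dx
=\int_\Omega(h,\phi-\Phi_\sigma)\,dx+o(1)\epsilon\rho^2=o(1)\epsilon\rho^2 .
\]
The integrand on the left is non-negative. Outside $Z$ we have $|\zeta|\le5$,
so there it is at least $c\epsilon|\zeta|^2$. By \eqref{load},
$\|\zeta1_Z\|_2=o(1)\rho$. We conclude that $c\rho^2\le o(1)\rho^2$, and so
$\rho=0$ when $A$ is large. Then \eqref{const} gives $s=\sigma$ and
$\phi=\Phi_\sigma$. Finally, $0=\int g^0_s\,dx=|\Omega|(\sigma-1)\epsilon$, so
that $\sigma=1$.
\end{proof}

\section{Proof of Theorems \ref{th:main} and \ref{th:none}}\label{sec:prf}
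Fix $A$ as in Lemma~\ref{lem:valley}. We work with the Lagrangian
$V(\nabla\phi)+\frac\lambda2|\nabla s|^2$, where $\lambda\ge1$ is chosen last.
The substitution $s\mapsto s/\sqrt\lambda$ restores \eqref{W}. If $m>7$, each
extra component $u$ receives the potential $u^2$, and then vanishes at every
solution. Put
\[
g^*(x,\phi,s)=M|\phi-\Phi_1(x)|^2+s^2 .
\]
On bounded ranges of $s$, the difference $g^0-g^*$ is bounded together with
each of its derivatives.

\subsection{Proof of Theorem \ref{th:main}}
\textbf{Step 1.} Let $\chi\in C_c^\infty((-4,4);[0,1])$ be equal to $1$ on
$[-3,3]$, and define
\[
g=g^*+\sum_{i=1}^{N-1}\chi(s-10i)\big\{g^0(x,\phi,s-10i)-g^*(x,\phi,s)\big\}
+e(s).
\]
Here $e$ is smooth and non-decreasing, and $e'$ is supported in the union of
the sets $2\le|s-10i|\le5$. We take $e'$ so large where $3\le|s-10i|\le4$ that
it exceeds the bounded terms of $g_s$ that contain $\chi'$. Then
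$g-g^*\in C_b^\infty$. By \eqref{sign}, $g_s<0$ for $s<0$, and $g_s>0$ for all
positive $s$ outside the intervals $I_i=[10i,10i+5/4]$.

\textbf{Step 2.} Let $(\phi,s)$ be an extremal. Testing $\lambda\Delta s=g_s$
with $\min\{s,0\}$ and with $\max\{s-10N,0\}$ gives $0\le s\le10N$. So $g_s$ is
bounded independently of $\lambda$, and by \eqref{osc} we can fix $\lambda$
such that $\mathrm{osc}\,s<1/2$ for all extremals. Since $\int g_s\,dx=0$, the
interval $[\mathrm{ess\,inf}\,s,\mathrm{ess\,sup}\,s]$ must contain $0$ or meet
some $I_i$.

In the first case $g-g^*$ is constant for the relevant values of $s$. Then
$s=0$, and $\phi=\Phi_1$ by \eqref{M}. In the second case $(\phi,s-10i)$ solves
\eqref{sys} and $s-10i\le2$, so Lemma~\ref{lem:valley} applies. The extremals
are therefore exactly
\[
y_0=(\Phi_1,0),\qquad y_i=(\Phi_1,10i+1),\quad i=1,\dots,N-1 .
\]

\textbf{Step 3.} Near $(\Phi_1(x),1)$ the potential $g^0$ reduces to
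$\mu(s)U(\phi-\Phi_1)+\int_0^s(t-1)\mu(t)\,dt$. Hence each $y_i(x)$ is a
non-degenerate local minimum of $g(x,\cdot)$, uniformly in $x$. As $g$ is
bounded below, there are $\eta,C>0$ such that
\[
g(x,y_i+z)-g(x,y_i)\ge\eta|z|^2-C|z|^{2+2/d}\quad\text{for all }z\in\R^m .
\]
By Lemma~\ref{lem:coer}, for small $\|\psi\|_2$,
\[
\int_\Omega\{V(\nabla\Phi_1+\nabla\psi)-V(\nabla\Phi_1)\}\,dx
=\int_0^1\CM_{(1,0,0)}(t\psi)\,\frac{dt}t
\ge\frac c2\|\psi\|_{1,2}^2-\frac\eta2\|\psi\|_2^2 .
\]
We add these estimates to the Dirichlet integral of the remaining components,
and absorb the term of order $2+2/d$ by \eqref{sob}. This proves
\eqref{strict}. \qed

\subsection{Proof of Theorem \ref{th:none}}
We reverse the force acting on $s$, and stop the valley just short of $s=1$.
Let $0<\epsilon<1/6$. Choose a smooth non-decreasing function $\hat s(s)$,
equal to $s$ for $s\le1-2\epsilon$ and to $1-\epsilon$ for $s\ge1$. Let
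$\chi_1,\chi_2:\R\to[0,1]$ be smooth, with $\chi_1=0$ for $s\le1$, $\chi_1=1$
for $s\ge2$, $\chi_2=0$ on $[-1,3]$, and $\chi_2=1$ outside $(-2,4)$. The
system
\begin{align*}
\nabla\cdot DV(\nabla\phi)&=h:=(1-\chi_1(s))\,g^0_\phi(x,\phi,\hat s)
+2M\chi_1(s)(\phi-\Phi_1),\\
\lambda\Delta s&=f:=-(1-\chi_2(s))\,g^0_s(x,\phi,\hat s)+2\chi_2(s)s
\end{align*}
has the required form. Suppose that $(\phi,s)$ solves it. As in
\eqref{apriori}, $\|\phi\|_{1,2}$ is bounded independently of $\epsilon$ and
$\lambda$, and $\int f\,dx=0$. Since $f<0$ for $s<0$ and $f>0$ for $s>4$, we
have $0\le s\le4$. By \eqref{osc}, $\mathrm{osc}\,s<\epsilon$ if $\lambda$ is
large.

If $s\le1-2\epsilon$ a.e., then $(\phi,s)$ solves \eqref{sys} with $-\lambda$
in place of $\lambda$, which contradicts Lemma~\ref{lem:valley}. Hence
$s\ge1-3\epsilon$ a.e. In particular $1-3\epsilon\le\hat s<1$, and $\Phi_t$ is
independent of $t$ in this range.

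We claim that $\psi=\phi-\Phi_1$ vanishes. If $s\ge2$ a.e., this follows from
\eqref{M}. Otherwise $s\le3$ a.e., and $\int f\,dx=0$ together with \eqref{gs}
gives $\int U(\psi)\,dx\le C\epsilon$. As in the proof of
Lemma~\ref{lem:valley}, $\|\psi\|_2$ is then as small as we please when
$\epsilon$ is small. For $|\psi|\le1$ we have
$g^0_\phi(x,\phi,\hat s)=\mu(\hat s)DU(\psi)$. Therefore
\[
(h,\psi)\ge\eta|\psi|^2-C|\psi|^{2+2/d}
\]
everywhere, with $\eta,C>0$ independent of $\epsilon$. We test the first
equation with $\psi$, and use Lemma~\ref{lem:coer} and \eqref{sob}. For small
$\epsilon$ this gives $\psi=0$, as claimed.

But then $f=(1-\chi_2)(1-\hat s)\mu(\hat s)+2\chi_2s>0$, which contradicts
$\int f\,dx=0$. \qed

\section{Proof of Theorem \ref{th:wells}}\label{sec:wells}
Under (H), $W$ has $p$-growth and is bounded below. Quasiconvexity then gives
$|W_F|\le C(1+|F|^{p-1})$, so $E$ is of class $C^1$. It also makes the integral
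of $W$ over any open subset of $\Omega$ sequentially weakly lower
semicontinuous \cite{acfu84}. The sets $\{E\le c\}$ are therefore compact in
$L^p$, and on them $L^p$ convergence is the same as weak convergence in
$W^{1,p}$.

\begin{lemma}[Connection Lemma]\label{lem:conn}
If $y_n\rightharpoonup y$ in $\CA$ and $\limsup E(y_n)<c$, then $y$ and
infinitely many $y_n$ lie in the same well at level $c$.
\end{lemma}

\begin{proof}
We use the Decomposition Lemma of \cite{fomupe98,kris94}. It states that a
bounded sequence in $W^{1,p}$ has a subsequence that agrees, outside sets of
vanishing measure, with a sequence whose gradients are $p$-equiintegrable.
Apply it to $y_n-y$, and cut off the new sequence in a boundary layer that
shrinks slowly enough. Along a subsequence we obtain $y_n=y+z_n+v_n$, where
$z_n\in W_0^{1,p}$, both $z_n$ and $v_n$ tend weakly to $0$, $|\nabla z_n|^p$
is equiintegrable, and $\nabla v_n\to0$ in measure. On the two paths below all
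maps tend to $y$ in $L^p$, uniformly along the path. So the term $g$
contributes only $o(1)$ to energy differences.

\textbf{Step 1.} We remove $v_n$, using an analog of the orthogonality
principle of \cite{grme07}. For each $\eta>0$,
\[
|W(x,F+Z)-W(x,F)-W^\infty(x,Z)|\le\eta|Z|^p+C_\eta(1+|F|^p).
\]
For $|Z|\le1$ the left-hand side is also at most $C|Z|(1+|F|^{p-1})$. Choose
$\epsilon_n\to0$ with $|\{|\nabla v_n|>\epsilon_n\}|\to0$. We use the first
bound on this set and the second on its complement. Uniformly in $t\in[0,1]$,
this gives
\[
E(y+z_n+tv_n)=E(y+z_n)+t^p\int_\Omega W^\infty(x,\nabla v_n)\,dx+o(1).
\]
Since $W^\infty\ge0$, the energy on this path is at most $E(y_n)+o(1)$.

\textbf{Step 2.} We remove $z_n$ by sweeping a front across $\Omega$. Let
$l_n=\|z_n\|_p^{1/2}+1/n$ and $y_{n,t}=y+\theta((x_1-t)/l_n)z_n$. As $t$ runs
through a long interval, this path joins $y$ to $y+z_n$. By equiintegrability,
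and because $\|z_n\|_p/l_n\to0$, the slab $t<x_1<t+l_n$ carries energy $o(1)$.
Thus, uniformly in $t$,
\[
E(y_{n,t})=E(y+z_n)+\int_{\Omega\cap\{x_1>t\}}
\{W(x,\nabla y)-W(x,\nabla y+\nabla z_n)\}\,dx+o(1).
\]
By lower semicontinuity the upper limit of the integral is non-positive for
each $t$. The integrals are equicontinuous in $t$, so this holds uniformly.
Hence both paths lie in $\{E<c\}$ for large $n$.
\end{proof}

Part (a) of the theorem follows at once. By Lemma~\ref{lem:conn}, a weak limit
point $y$ of a minimizing sequence in a well lies in that well, and so
minimizes $E$ there. A sequence of lower energy that tends to $y$ in $L^p$
would enter the same well, which is impossible. Similarly, a sequence in
$\{E\le c'\}$ cannot have all its terms in different wells at level $c$.

We turn to part (b). All wells are now at level $c$. Call a point of
$X=\{E\le c\}$ \emph{simple} if some $L^p$ neighborhood of it meets only one
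well. Since no extremal has energy $c$, every neighborhood of every point of
$X$ meets at least one well.

\textbf{Step 1.} We show that each $y$ with $E(y)=c$ is simple. Choose
$\varphi\in\Var(\CA)$ with $E'(y)\varphi=-3$. There is $\tau>0$ such that
\[
|E'(u+t\varphi)\varphi-E'(u)\varphi|\le\tfrac12
\quad\text{for all }u\in X,\ |t|\le\tau .
\]
To see this, use the uniform continuity of $W_F$ and $g_y$ where $u$, $\varphi$
and their gradients are below a large constant. The complementary set has small
measure, and there H\"older's inequality applies.

It follows that $E(y-\tau\varphi)>c+2\tau$. By lower semicontinuity the same
inequality holds with any nearby $u\in X$ in place of $y$. For such $u$ we get
$E'(u+t\varphi)\varphi\le-1$ when $|t|\le\tau$. Now let $u_n\to y$ in $L^p$,
with $E(u_n)<c$. For large $n$, the maps $u_n$ and $u_n+\tau\varphi$ lie in one
well, and $E(u_n+\tau\varphi)\le c-\tau$. By Lemma~\ref{lem:conn}, infinitely
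many $u_n$ lie in the well of $y+\tau\varphi$. So $y$ is simple.

\textbf{Step 2.} Suppose that all points of $X$ are simple. Assigning to each
point its nearby well gives a locally constant function on $X$. By the
definition of $c$, it takes different values at $y_0$ and $y_1$. So $X$ splits
into two disjoint $L^p$-compact sets containing $y_0$ and $y_1$ respectively.
Every path from $y_0$ to $y_1$ then contains a point whose $L^p$ distance from
$X$ is at least a fixed positive number. On paths with $\max E\to c$, such
points have a limit point in $X$, which is a contradiction.

\textbf{Step 3.} By Steps 1 and 2 there are a map $y$ with $E(y)<c$, and maps
$v_n\rightharpoonup y$ that lie in wells $\CW_n$ not containing $y$. Fix $r>0$
such that $E<c$ on the ball $\{u\in\CA:\|u-y\|_{1,p}\le r\}$. The sets
\[
X_n=\{u\in\CW_n:E(u)\le E(v_n),\ \|u-v_n\|_{1,p}\le r\}
\]
are weakly compact, by Lemma~\ref{lem:conn}. Define $\eta_n>0$ by
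$\eta_n^2=c-\min_{X_n}E$. Then $\eta_n\to0$. Otherwise Lemma~\ref{lem:conn}
would connect some $\CW_n$ to a point of that ball, and hence to $y$.

Let $u_n$ minimize $E_n=E+\eta_n\|\cdot-v_n\|_{1,p}^p$ on $X_n$. Comparison
with $v_n$ gives $\|u_n-v_n\|_{1,p}^p\le\eta_n$. Thus $u_n\rightharpoonup y$
and $E(u_n)\to c$.

Finally, fix $n$ with $\eta_n<r^p$. Suppose that $u^k\to u_n$ in $L^p$ and
$E_n(u^k)<E_n(u_n)$. Then $E(u^k)\le E(v_n)<c$, so infinitely many $u^k$ lie in
$\CW_n$. Lower semicontinuity of $E$ gives
\[
\limsup_{k\to\infty}\|u^k-v_n\|_{1,p}\le\|u_n-v_n\|_{1,p}<r .
\]
Hence some $u^k$ lies in $X_n$, contrary to the choice of $u_n$. So $u_n$ is an
$L^p$-local minimizer of $E_n$, and Theorem~\ref{th:wells} is proved. \qed

\begin{thebibliography}{99}

\bibitem{acfu84} E.~Acerbi and N.~Fusco.
Semicontinuity problems in the calculus of variations.
{\em Arch. Rational Mech. Anal.}, 86:125--145, 1984.

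\bibitem{amra73} A.~Ambrosetti and P.~H. Rabinowitz.
Dual variational methods in critical point theory and applications.
{\em J. Funct. Anal.}, 14:349--381, 1973.

\bibitem{ball02} J.~M. Ball.
Some open problems in elasticity.
In {\em Geometry, mechanics, and dynamics}, pages 3--59. Springer, New York, 2002.

\bibitem{baja15} J.~M. Ball and R.~D. James.
Incompatible sets of gradients and metastability.
{\em Arch. Ration. Mech. Anal.}, 218:1363--1416, 2015.

\bibitem{camp17} J.~Campos Cordero.
Boundary regularity and sufficient conditions for strong local minimizers.
{\em J. Funct. Anal.}, 272:4513--4587, 2017.

\bibitem{cako20} J.~Campos Cordero and K.~Koumatos.
Necessary and sufficient conditions for the strong local minimality of $C^1$
extremals on a class of non-smooth domains.
{\em ESAIM Control Optim. Calc. Var.}, 26:49, 2020.

\bibitem{fomupe98} I.~Fonseca, S.~M\"uller, and P.~Pedregal.
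Analysis of concentration and oscillation effects generated by gradients.
{\em SIAM J. Math. Anal.}, 29:736--756, 1998.

\bibitem{grme07} Y.~Grabovsky and T.~Mengesha.
Direct approach to the problem of strong local minima in calculus of variations.
{\em Calc. Var. Partial Differential Equations}, 29:59--83, 2007.
arXiv:math/0509702.

\bibitem{grme09} Y.~Grabovsky and T.~Mengesha.
Sufficient conditions for strong local minima: the case of $C^1$ extremals.
{\em Trans. Amer. Math. Soc.}, 361:1495--1541, 2009.

\bibitem{guti26} A.~Guerra and R.~Tione.
A singular minimizer of a smooth strongly polyconvex functional in two dimensions.
arXiv:2609.32404, 2026.

\bibitem{kris94} J.~Kristensen.
Finite functionals and Young measures generated by gradients of Sobolev functions.
Mat-Report 1994-34, Technical University of Denmark, 1994.

\bibitem{krta03} J.~Kristensen and A.~Taheri.
Partial regularity of strong local minimizers in the multi-dimensional calculus
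of variations. {\em Arch. Ration. Mech. Anal.}, 170:63--89, 2003.

\bibitem{leli65} J.~Leray and J.-L. Lions.
Quelques r\'esultats de Vi\v{s}ik sur les probl\`emes elliptiques non
lin\'eaires par les m\'ethodes de Minty-Browder.
{\em Bull. Soc. Math. France}, 93:97--107, 1965.

\bibitem{mull99} S.~M\"uller.
Variational models for microstructure and phase transitions.
In {\em Calculus of variations and geometric evolution problems}, volume 1713 of
{\em Lecture Notes in Math.}, pages 85--210. Springer, Berlin, 1999.

\bibitem{musv03} S.~M\"uller and V.~\v{S}ver\'ak.
Convex integration for Lipschitz mappings and counterexamples to regularity.
{\em Ann. of Math.}, 157:715--742, 2003.

\bibitem{posi97} K.~D.~E. Post and J.~Sivaloganathan.
On homotopy conditions and the existence of multiple equilibria in finite
elasticity. {\em Proc. Roy. Soc. Edinburgh Sect. A}, 127:595--614, 1997.

\bibitem{puse85} P.~Pucci and J.~Serrin.
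A mountain pass theorem.
{\em J. Differential Equations}, 60:142--149, 1985.

\bibitem{sver92} V.~\v{S}ver\'ak.
Rank-one convexity does not imply quasiconvexity.
{\em Proc. Roy. Soc. Edinburgh Sect. A}, 120:185--189, 1992.

\bibitem{szek04} L.~Sz\'ekelyhidi, Jr.
The regularity of critical points of polyconvex functionals.
{\em Arch. Ration. Mech. Anal.}, 172:133--152, 2004.

\bibitem{tahe05} A.~Taheri.
Local minimizers and quasiconvexity: the impact of topology.
{\em Arch. Ration. Mech. Anal.}, 176:363--414, 2005.

\bibitem{zhan88} K.~Zhang.
On the Dirichlet problem for a class of quasilinear elliptic systems of partial
differential equations in divergence form.
In {\em Partial differential equations (Tianjin, 1986)}, volume 1306 of
{\em Lecture Notes in Math.}, pages 262--277. Springer, Berlin, 1988.

\bibitem{zhan01} K.~Zhang.
A two-well structure and intrinsic mountain pass points.
{\em Calc. Var. Partial Differential Equations}, 13:231--264, 2001.

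\end{thebibliography}
\end{document}
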